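\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,bm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{openproblem}[theorem]{Open problem}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\T}{\intercal}
\newcommand{\Bin}{\operatorname{Bin}}

\title{The reverse Sidorenko inequality for antiferromagnetic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an antiferromagnetic Potts model, with any number of colors, at any temperature, and in any external field. We show that every graph $G$ without isolated vertices satisfies
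\[
\hom(G,H)\le\prod_{uv\in E(G)}\hom(K_{d_u,d_v},H)^{1/(d_ud_v)}.
\]
In particular, $K_{d,d}$ has the largest Potts free energy among $d$-regular graphs, as conjectured by Davies, Jenssen, Perkins, and Roberts.

Sah, Sawhney, Stoner, and Zhao conjectured the same inequality for every model with at most one positive eigenvalue. We prove their conjecture for unweighted graphs $H$ and for models with at most three spins, and we disprove it with five spins. It is false for regular graphs too: the largest possible ratio of $\hom(G,H)^{1/|V(G)|}$ to $\hom(K_{d,d},H)^{1/(2d)}$, over $d$-regular $G$ and all such $H$, is $d^{\Theta(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Colorings, Potts models, and graph homomorphisms}

A \emph{model} is a symmetric function $H\colon\Omega\times\Omega\to\RR_{\ge0}$ on a finite set $\Omega$ of \emph{spins} (or \emph{colors}), together with a \emph{weight function} $\lambda\colon\Omega\to\RR_{\ge0}$. Its partition function on a graph $G=(V,E)$ is
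\[
\hom(G,H):=\sum_{\bx\in\Omega^V}\prod_{uv\in E}H(x_u,x_v)\prod_{v\in V}\lambda(x_v).
\]
We call $H$ a \emph{Potts kernel} if
\[
H(x,y)=1\quad\text{for }x\ne y,\qquad H(x,x)=\beta_x\in[0,1].
\]
The usual antiferromagnetic $q$-state Potts model has $|\Omega|=q$, $\lambda=1$, and all $\beta_x$ equal to some $\beta\in[0,1]$. We write $P_{q,\beta}(G)$ for its partition function, so $P_{q,0}(G)$ counts proper $q$-colorings. Writing $d_v$ for the degree of $v$, we are concerned with two questions.

\begin{question}\label{q:potts}
Given $d$, $q$, and $\beta$, which $d$-regular graph has the largest value of $P_{q,\beta}(G)^{1/|V(G)|}$?
\end{question}

\begin{question}\label{q:models}
Which models are \emph{biclique-maximizing}, meaning that every graph $G$ without isolated vertices satisfies
\begin{equation}\label{eq:biclique}
\hom(G,H)\le\prod_{uv\in E(G)}\hom(K_{d_u,d_v},H)^{1/(d_ud_v)}\,?
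\end{equation}
\end{question}

For $d$-regular $G$, inequality \eqref{eq:biclique} reads $\hom(G,H)^{1/|V(G)|}\le\hom(K_{d,d},H)^{1/(2d)}$. Kahn~\cite{Kahn} proved this for independent sets in bipartite graphs. Galvin and Tetali~\cite{GT} and Galvin~\cite{Gal} extended his entropy argument to all models, still for bipartite $G$. Zhao~\cite{Zhao10,Zhao11} handled non-bipartite $G$ for independent sets and for the Ising model $q=2$.

Davies, Jenssen, Perkins, and Roberts~\cite[Conjecture~1]{DJPR} conjectured that the answer to Question~\ref{q:potts} is always $K_{d,d}$. They proved this for $d=3$, and Davies~\cite{Dav} proved it for $d=4$ and $q\ge5$, in both cases by computer-assisted linear programming. Sah, Sawhney, Stoner, and Zhao~\cite{SSSZ} then proved \eqref{eq:biclique} for every model when $G$ is triangle-free. They also proved it for every $G$ when $H$ is a Potts kernel with all $\beta_x\in\{0,1\}$ and $\lambda=1$, and they singled out the case $0<\beta_x<1$ as beyond their method. We settle this case.

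\begin{theorem}\label{thm:regular}
For every $d$-regular graph $G$ with $d\ge1$, every positive integer $q$, and every $\beta\in[0,1]$,
\[
P_{q,\beta}(G)^{1/|V(G)|}\le P_{q,\beta}(K_{d,d})^{1/(2d)}.
\]
\end{theorem}

Lee and Seo~\cite{LS} recently showed that $K_{d+1}$ is the minimizer, so both free energy bounds conjectured in~\cite{DJPR} now hold. Our result extends to irregular graphs, unequal $\beta_x$, and external fields.

\begin{theorem}\label{thm:potts}
Every Potts kernel, with any weight function, is biclique-maximizing.
\end{theorem}

\subsection{A graphical Brascamp--Lieb inequality with triangles}

For vectors $\by\in\Omega^m$ and $\bz\in\Omega^n$, a weight function $B$, and a function $f\colon\Omega^2\to\RR_{\ge0}$, write $B(\by)=\prod_iB(y_i)$ and $f(\by,\bz)=\prod_{i,j}f(y_i,z_j)$. A single spin counts as a vector of length one. Set
\[
Z_{m,n}(B,C;f):=\sum_{\by\in\Omega^m,\ \bz\in\Omega^n}B(\by)C(\bz)f(\by,\bz).
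\]
Our main inequality allows a separate weight function on each vertex and an arbitrary function on each edge that lies in no triangle.

\begin{theorem}\label{thm:main}
Let $G=(V,E)$ be a graph without isolated vertices. Let $\lambda_v\colon\Omega\to\RR_{\ge0}$ for $v\in V$, and $f_{uv}\colon\Omega^2\to\RR_{\ge0}$ for $uv\in E$, where $f_{uv}(x,y)=f_{vu}(y,x)$. Suppose that in each triangle of $G$, all three edges carry one and the same Potts kernel. Then
\begin{equation}\label{eq:main}
\sum_{\bx\in\Omega^V}\prod_{uv\in E}f_{uv}(x_u,x_v)\prod_{v\in V}\lambda_v(x_v)
\le\prod_{uv\in E}Z_{d_v,d_u}(\lambda_u,\lambda_v;f_{uv})^{1/(d_ud_v)}.
\end{equation}
\end{theorem}

Theorems~\ref{thm:regular} and~\ref{thm:potts} are special cases. So are the graphical Brascamp--Lieb inequality for triangle-free graphs (on finite spin sets) and the list coloring inequality of~\cite[Theorems~1.12 and~4.1]{SSSZ}.

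\subsection{Antiferromagnetic models need not be biclique-maximizing}

A model is \emph{antiferromagnetic} if the matrix $H$ has at most one positive eigenvalue, counted with multiplicity. Potts kernels are examples. Conjecture~1.16 of~\cite{SSSZ} asserts that all antiferromagnetic models are biclique-maximizing, and it is proved there for two spins. Lee, Oh, and Seo~\cite{LOS} verified the inequality when $G$ is obtained from a bipartite graph by blowing up vertices into cliques. The conjecture is recorded as open in~\cite{LS}. Theorem~\ref{thm:main} gives two more families of models.

\begin{corollary}\label{cor:small}
An antiferromagnetic model is biclique-maximizing if its matrix has entries in $\{0,1\}$, or if it has at most three spins. In both cases \eqref{eq:main} holds with all $f_{uv}=H$ and arbitrary $\lambda_v$.
\end{corollary}

The full conjecture, however, is false.

\begin{theorem}\label{thm:five}
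There is an antiferromagnetic model with five spins for which \eqref{eq:biclique} fails when $G=K_{1,2,3}$.
\end{theorem}

This example relies on unequal degrees. One may therefore hope that the conjecture holds for regular graphs, which is the form stated in~\cite{LOS}. Define
\[
\rho_d:=\sup_{G,H}\frac{\hom(G,H)^{1/|V(G)|}}{\hom(K_{d,d},H)^{1/(2d)}},
\]
where $G$ is $d$-regular and $H$ is a nonzero antiferromagnetic model with positive weights. The conjecture predicts $\rho_d=1$. Without the eigenvalue condition, the supremum is infinite for every $d\ge2$, as $K_{d+1}$ and a large identity matrix show. The true growth is polynomial.

\begin{theorem}\label{thm:rho}
There are absolute constants $c,C>0$ such that, for all $d\ge2$,
\[
c\,d^{1/120}\le\rho_d\le d^{C}.
\]
In particular, for every sufficiently large $d$ there is an antiferromagnetic model for which $K_{d,d}$ is not the maximizer among $d$-regular graphs.
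\end{theorem}

Since the bipartite double cover $G\times K_2$ is triangle-free, these examples also refute the inequality $\hom(G,H)^2\le\hom(G\times K_2,H)$ for antiferromagnetic $H$, conjectured by Lee, Oh, and Seo. They say nothing about Zhao's conjecture~\cite{Zhao11} that it holds for $H=K_q$.

We do not prove the stronger conjecture of~\cite{DJPR} on the internal energy of the Potts model, and we leave the following open.

\begin{openproblem}
Is every antiferromagnetic model with four spins biclique-maximizing? What is the smallest $d$ with $\rho_d>1$? Does $\log\rho_d/\log d$ converge, and to what?
\end{openproblem}

\subsection{Relation to previous work}

The induction that proves Theorem~\ref{thm:main}, including its two localization steps, is that of~\cite{SSSZ}, and Lemma~\ref{lem:logconvex} is a special case of their mixed-norm inequality. The new step is Lemma~\ref{lem:triangle}, which cuts a triangle open using one application of Chebyshev's association inequality. It replaces the symmetric polynomial inequalities of~\cite{SSSZ} and does not need hard constraints.

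The counterexamples hide a ferromagnetic model inside an antiferromagnetic one. They then use two known advantages that ferromagnetic models give to graphs with triangles: a third-order gain at high temperature~\cite[Proposition~1.10]{SSSZ}, and a gain from having small components, which Sernau~\cite{Ser} also exploited. The upper bound on $\rho_d$ combines the conditionally independent copies of~\cite{Kahn,GT} with conditioning on a few spins to suppress correlations, a standard tool in mean-field approximation (see~\cite{JKR,Eld}).

\subsection*{Organization}
Section~\ref{sec:toy} works out the case of a single triangle. Section~\ref{sec:potts} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:small}. Section~\ref{sec:counter} proves Theorem~\ref{thm:five} and the lower bound in Theorem~\ref{thm:rho}, and Section~\ref{sec:upper} proves the upper bound.

\section{A toy calculation}\label{sec:toy}

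Let $G$ be a triangle with weight functions $A,B,C$, and let every edge carry $H$. Each factor on the right of \eqref{eq:main} is then the Schatten $4$-norm of $H$ as an operator between two of the spaces $L^2(A)$, $L^2(B)$, $L^2(C)$. It is at least the corresponding operator norm, which we denote by $\sigma_{AB}$, $\sigma_{AC}$, or $\sigma_{BC}$.

\smallskip\noindent\textbf{A Potts kernel.}
Assume that all entries are positive, and put $s(y)=\sum_zC(z)H(y,z)$. Let $Y$ be a random spin with law proportional to $B(y)s(y)^2$. If the first vertex has color $x$, the other two vertices contribute
\[
\|s\|_{L^2(B)}^2\,\EE\bigl[W\bigl(1-(1-\beta_x)C(x)W\bigr)\bigr],\qquad\text{where }W=\frac{H(x,Y)}{s(Y)}.
\]
One factor inside the expectation increases with $W$ and the other decreases. So the expectation is at most the product of the two expectations, and the contribution is at most
\[
\Bigl(\sum_yB(y)s(y)H(x,y)\Bigr)\Bigl(\sum_zC(z)h(z)H(x,z)\Bigr),\qquad
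h(z)=\frac{\sum_yB(y)s(y)H(y,z)}{\|s\|_{L^2(B)}^2}.
\]
The edge opposite $x$ has disappeared. Summing against $A$ and applying Cauchy--Schwarz gives at most $\sigma_{AB}\sigma_{AC}\|s\|_{L^2(B)}\|h\|_{L^2(C)}\le\sigma_{AB}\sigma_{AC}\sigma_{BC}$, as required.

\smallskip\noindent\textbf{Another antiferromagnetic kernel.}
Let $p_0=0$, let $p_1,p_2,p_3$ be unit vectors in the plane at angles $2\pi/3$, and set $H(x,y)=1-\langle p_x,p_y\rangle$. This matrix is antiferromagnetic. Let $A,B,C$ be the indicators of $\{0,1\}$, $\{0,2\}$, $\{0,3\}$. Every edge now sees the positive definite matrix
$F=\left(\begin{smallmatrix}1&1\\1&3/2\end{smallmatrix}\right)$. The two sides of \eqref{eq:main} are $\operatorname{tr}F^3$ and $(\operatorname{tr}F^4)^{3/4}$, and the first is strictly larger. So with vertex-dependent weights, the number three in Corollary~\ref{cor:small} is best possible. In Section~\ref{sec:counter} we make the graph itself impose such lists.

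\section{Inequality for Potts kernels}\label{sec:potts}

For $g\colon\Omega^m\to\RR_{\ge0}$ and a weight function $B$, write $\|g\|_{p,B}:=\bigl(\sum_{\by\in\Omega^m}B(\by)g(\by)^p\bigr)^{1/p}$.

\subsection{Some preliminary inequalities}

\begin{lemma}\label{lem:apex}
Let $f\colon\Omega^2\to\RR_{\ge0}$, let $A,B$ be weight functions, and let $1\le m\le a$ and $n\ge1$ be integers. For $g\colon\Omega^m\to\RR_{\ge0}$, put $T_g(x)=\sum_{\by\in\Omega^m}B(\by)g(\by)f(x,\by)$. Then
\[
\|T_g\|_{a/m,A}\le\|g\|_{1+1/n,B}\;Z_{n+1,a}(A,B;f)^{\frac{m}{a(n+1)}}.
\]
\end{lemma}

\begin{proof}
Let $p'\in(1,\infty]$ be the exponent conjugate to $a/m$, and let $\theta\ge0$ have norm at most $1$ in $L^{p'}(A)$. H\"older's inequality in $\by$ gives
\[
\sum_xA(x)\theta(x)T_g(x)\le\|g\|_{1+1/n,B}\;Z_{n+1,m}(A\theta,B;f)^{1/(n+1)}.
\]
For $\bx\in\Omega^{n+1}$ put $t(\bx)=\sum_yB(y)f(\bx,y)$. H\"older's inequality in $\bx$ gives
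\[
Z_{n+1,m}(A\theta,B;f)=\sum_{\bx}A(\bx)\theta(\bx)t(\bx)^m\le\Bigl(\sum_{\bx}A(\bx)t(\bx)^a\Bigr)^{m/a}=Z_{n+1,a}(A,B;f)^{m/a}.
\]
Now take the supremum over $\theta$.
\end{proof}

The next lemma follows from~\cite[Lemma~3.2]{SSSZ}. We include the short proof.

\begin{lemma}\label{lem:logconvex}
Let $r\colon\Omega\to\RR_{\ge0}$ be a random function, $C$ a weight function, and $p>1$. For $\bz\in\Omega^k$ put $h_k(\bz)=\EE\prod_{j=1}^kr(z_j)$. Then $\|h_n\|_{p,C}\le\|h_{n+1}\|_{p,C}^{n/(n+1)}$ for every $n\ge1$.
\end{lemma}

\begin{proof}
Let $M_k=\|h_k\|_{p,C}^p$. As $M_0=1$, it suffices to show $M_{k+1}^2\le M_kM_{k+2}$. Fix $\bz\in\Omega^k$, and set $\theta(z)=h_{k+1}(\bz,z)^{p-1}$ and
\[
a=\sum_zC(z)h_{k+1}(\bz,z)^p,\qquad b=\sum_{z,z'}C(z)C(z')h_{k+2}(\bz,z,z')^p.
\]
Then $a=\EE\bigl[\prod_jr(z_j)\cdot\sum_zC(z)\theta(z)r(z)\bigr]$. By Cauchy--Schwarz and then H\"older,
\[
a^2\le h_k(\bz)\sum_{z,z'}C(z)C(z')\theta(z)\theta(z')h_{k+2}(\bz,z,z')\le h_k(\bz)\,a^{2-2/p}\,b^{1/p}.
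\]
Hence $a\le(h_k(\bz)^pb)^{1/2}$. Sum this against $C(\bz)$ and apply Cauchy--Schwarz once more.
\end{proof}

\begin{lemma}[Local inequality for triangles]\label{lem:triangle}
Let $H$ be a Potts kernel, and write $H_x=H(x,\cdot)$. Let $B,C$ be weight functions and $m,n\ge1$. There are $g\colon\Omega^m\to\RR_{\ge0}$ and $h\colon\Omega^n\to\RR_{\ge0}$ such that, for every $x\in\Omega$,
\begin{equation}\label{eq:cut}
Z_{m,n}(BH_x,CH_x;H)\le\Bigl(\sum_{\by\in\Omega^m}B(\by)g(\by)H(x,\by)\Bigr)\Bigl(\sum_{\bz\in\Omega^n}C(\bz)h(\bz)H(x,\bz)\Bigr),
\end{equation}
and
\begin{equation}\label{eq:norms}
\|g\|_{1+1/n,B}\,\|h\|_{1+1/m,C}\le Z_{m+1,n+1}(B,C;H)^{\frac{mn}{(m+1)(n+1)}}.
\end{equation}
\end{lemma}

\begin{proof}
For $\by\in\Omega^m$ put $s(\by)=\sum_zC(z)H(\by,z)$, and let $Z=\sum_{\by}B(\by)s(\by)^{n+1}$. If $s(\by)=0$, then $H(\by,z)=0$ whenever $C(z)>0$, so $\by$ contributes to none of the partition functions in the lemma. In particular, if $Z=0$ we may take $g=h=0$.

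Otherwise, let $\bm Y$ have law $B(\by)s(\by)^{n+1}/Z$, and let $r(z)=H(\bm Y,z)/s(\bm Y)$. Note that $\sum_zC(z)r(z)=1$. Define $h_k$ as in Lemma~\ref{lem:logconvex}, and take
\[
g=s^n,\qquad h=h_n.
\]

Fix $x$. Since $H$ is a Potts kernel,
\[
U:=\sum_zC(z)H(x,z)r(z)=1-(1-\beta_x)C(x)r(x).
\]
Thus $U$ is nonnegative and is a nonincreasing function of $r(x)$. By Chebyshev's association inequality,
\[
Z_{m,n}(BH_x,CH_x;H)=Z\,\EE[r(x)U^n]\le Z\,\EE[r(x)]\cdot\EE[U^n].
\]
Here $Z\,\EE[r(x)]$ is the first factor in \eqref{eq:cut}. Expanding the $n$th power shows that $\EE[U^n]$ is the second factor.

For \eqref{eq:norms}, we have $\|g\|_{1+1/n,B}=Z^{n/(n+1)}$. For $\bz\in\Omega^{n+1}$ with $C(\bz)>0$,
\[
h_{n+1}(\bz)=\frac1Z\Bigl(\sum_yB(y)H(y,\bz)\Bigr)^m,
\quad\text{so}\quad
\|h_{n+1}\|_{1+1/m,C}=\frac{Z_{m+1,n+1}(B,C;H)^{m/(m+1)}}{Z}.
\]
Lemma~\ref{lem:logconvex} bounds $\|h\|_{1+1/m,C}$ by the $\frac{n}{n+1}$th power of this quantity, and the powers of $Z$ cancel.
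\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We induct on $|V|$, starting from the empty graph. Let $\Phi_{uv}$ be the factor of the edge $uv$ on the right of \eqref{eq:main}. Choose a vertex $w$ of maximum degree $a$, and let $L$ be the set of its neighbors of degree one. Let $E_{11}$ be the set of edges inside $N(w)$. Let $E_{12}$ be the set of edges $vu$ with $v\in N(w)$ and $u\notin N(w)\cup\{w\}$.

\smallskip\noindent\textbf{First localization.}
Giving $w$ the color $x$ replaces $\lambda_v$ by $\lambda_v^x:=\lambda_vf_{wv}(x,\cdot)$ for each $v\in N(w)$. We sum over the colors of $L$ directly and apply the induction hypothesis to $G-w-L$, which has no isolated vertices. An edge that does not meet $N(w)$ contributes $\Phi_{uv}$, just as it does in \eqref{eq:main}. So it is enough to prove
\begin{equation}\label{eq:local}
\sum_x\lambda_w(x)\prod_{v\in L}F_v(x)\prod_{vu\in E_{11}\cup E_{12}}F_{vu}(x)\le\prod_{v\in N(w)}\Phi_{wv}\prod_{vu\in E_{11}\cup E_{12}}\Phi_{vu},
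\end{equation}
where $F_v(x)=\sum_y\lambda_v^x(y)$ and
\[
F_{vu}(x)=\begin{cases}
Z_{m,n}(\lambda_v^x,\lambda_u;f_{vu})^{1/(mn)}&\text{if }vu\in E_{12},\text{ with }(m,n)=(d_u,\,d_v-1),\\
Z_{m,n}(\lambda_v^x,\lambda_u^x;f_{vu})^{1/(mn)}&\text{if }vu\in E_{11},\text{ with }(m,n)=(d_u-1,\,d_v-1).
\end{cases}
\]

\smallskip\noindent\textbf{Second localization.}
Let $v\in N(w)\setminus L$, $n=d_v-1$, and $1\le m\le a$. Lemma~\ref{lem:apex}, with $(A,B,f)=(\lambda_w,\lambda_v,f_{wv})$, says that every $g\colon\Omega^m\to\RR_{\ge0}$ satisfies
\begin{equation}\label{eq:apex}
\bigl\|T_g^{1/(mn)}\bigr\|_{a(d_v-1),\lambda_w}\le\|g\|_{1+1/n,\lambda_v}^{1/(mn)}\,\Phi_{wv}^{1/(d_v-1)}.
\end{equation}
We estimate the three kinds of factors in \eqref{eq:local}.
\begin{itemize}
\item For $v\in L$, we have $\|F_v\|_{a,\lambda_w}=\Phi_{wv}$.
\item For $vu\in E_{12}$, we have $F_{vu}=T_g^{1/(mn)}$ with $g(\by)=\bigl(\sum_z\lambda_u(z)f_{vu}(\by,z)\bigr)^n$. Since $\|g\|_{1+1/n,\lambda_v}=\Phi_{vu}^{mn}$, inequality \eqref{eq:apex} gives
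\[
\|F_{vu}\|_{a(d_v-1),\lambda_w}\le\Phi_{vu}\Phi_{wv}^{1/(d_v-1)}.
\]
\item For $vu\in E_{11}$, the edges of the triangle $wvu$ carry a common Potts kernel. Lemma~\ref{lem:triangle} gives $F_{vu}\le T_g^{1/(mn)}T_h^{1/(mn)}$, where $T_h$ is formed using the edge $wu$. Apply \eqref{eq:apex} at $v$, and at $u$ with $m$ and $n$ exchanged. By \eqref{eq:norms},
\[
\bigl\|T_g^{1/(mn)}\bigr\|_{a(d_v-1),\lambda_w}\bigl\|T_h^{1/(mn)}\bigr\|_{a(d_u-1),\lambda_w}\le\Phi_{vu}\Phi_{wv}^{1/(d_v-1)}\Phi_{wu}^{1/(d_u-1)}.
\]
\end{itemize}
Each $v\in L$ accounts for one norm with exponent $a$. Each other neighbor $v$ accounts for $d_v-1$ norms with exponent $a(d_v-1)$. The reciprocals of all the exponents therefore sum to $1$, and H\"older's inequality yields \eqref{eq:local}. \qed

\subsection{Unweighted models and models with three spins}

We record two facts that are also used later. The first concerns \emph{rescaling}. Replacing $H(x,y)$ by $u(x)u(y)H(x,y)$, where $u>0$, preserves the number of positive eigenvalues. On both sides of \eqref{eq:main} it has the same effect as multiplying each $\lambda_v$ by $u^{d_v}$, because a copy of $v$ in a biclique still has degree $d_v$. The second fact is standard.

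\begin{lemma}\label{lem:lorentz}
Let $H$ be antiferromagnetic with no zero row, and let $\alpha\in\RR_{\ge0}^\Omega$ satisfy $\alpha^\T H\alpha>0$. Then $u=H\alpha/\sqrt{\alpha^\T H\alpha}$ has positive entries, and $uu^\T-H$ is positive semidefinite.
\end{lemma}

\begin{proof}
Write any vector as $\xi=c\alpha+\xi'$ with $\alpha^\T H\xi'=0$. Then $\xi^\T H\xi=(u^\T\xi)^2+\xi'^\T H\xi'$. The last term is nonpositive, since otherwise $H$ would be positive definite on a plane. If $u(x)=0$, the diagonal entry of $uu^\T-H$ at $x$ is $-H(x,x)\le0$. That row of $uu^\T-H$ then vanishes, and so does the same row of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Spins with zero rows may be deleted. By~\cite[Section~3]{LOS}, an antiferromagnetic $0$--$1$ matrix with no zero row is a blow-up of a complete graph with at most one loop. Merging identical spins and adding their weights turns it into a Potts kernel, so Theorem~\ref{thm:main} applies.

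Now let $\Omega=\{1,2,3\}$; smaller models are covered by duplicating a spin with weight zero. With $u$ as in Lemma~\ref{lem:lorentz}, the matrix $H+\epsilon uu^\T$ is antiferromagnetic, so by continuity we may assume that all entries are positive. After rescaling, the three off-diagonal entries equal $1$. The $2\times2$ principal minors are nonpositive, so the diagonal entries satisfy $\beta_i\beta_j\le1$ for $i\ne j$. If every $\beta_i\le1$, then Theorem~\ref{thm:main} applies.

Otherwise, label the spins so that $\beta_2>1$. The four contiguous $2\times2$ minors are $\beta_1\beta_2-1$, $\beta_2\beta_3-1$, and $1-\beta_2$ (twice), all nonpositive. As the entries are positive, it follows that
\[
H(x,y)H(x',y')\le H(x,y')H(x',y)\qquad\text{whenever }x\le x',\ y\le y'.
\]
We finish with a form of Zhao's swapping trick~\cite{Zhao10,Zhao11}; see also~\cite{Csi}. Configurations on $G\sqcup G$ and on $G\times K_2$ both assign an ordered pair of spins to each $v\in V$. Fix the unordered pairs, and encode their orders by signs $\epsilon_v=\pm1$, counting each sign with weight $1/2$ when the two spins agree. An edge $uv$ contributes $P_{uv}-\epsilon_u\epsilon_vQ_{uv}$ for $G\sqcup G$ and $P_{uv}+\epsilon_u\epsilon_vQ_{uv}$ for $G\times K_2$, where $P_{uv},Q_{uv}\ge0$ do not depend on the signs.

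Expand the product over edges and sum over the signs. The two expansions agree term by term up to sign, and every term for $G\times K_2$ is nonnegative. So the square of the left side of \eqref{eq:main} is at most the partition function of $G\times K_2$. This graph is triangle-free, and Theorem~\ref{thm:main} bounds its partition function by the square of the right side of \eqref{eq:main}.
\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{Embedding a ferromagnetic model}

Let $J$ denote an all-ones matrix.

\begin{lemma}\label{lem:embed}
Let $F$ be a symmetric matrix indexed by $\Xi$, with entries in $[1,3/2]$, such that $F-J$ is positive semidefinite. On $\{1,2,3\}\times\Xi$, define
\[
\widehat F\bigl((s,\xi),(s',\xi')\bigr)=\begin{cases}F(\xi,\xi')&\text{if }s\ne s',\\3-2F(\xi,\xi')&\text{if }s=s'.\end{cases}
\]
Then $\widehat F$ is antiferromagnetic, and $0\le\widehat F((s,\xi),(s',\xi'))\le F(\xi,\xi')$.
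\end{lemma}

\begin{proof}
The bounds follow from $1\le F\le3/2$. Also $\widehat F=J-(3I_3-J_3)\otimes(F-J)$, which is a rank-one matrix minus a positive semidefinite one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:five}}

The graph $G=K_{1,2,3}$ has six triangles, and its three parts have degrees $5$, $4$, and $3$. Consider the Ising model on $\{0,1\}$ with spin weights $1/2$ and edge weights $1+\epsilon$ for equal spins and $1-\epsilon$ for unequal spins. Its partition function is $\sum_S\epsilon^{|S|}$, summed over edge sets $S$ with all degrees even. This is $1+6\epsilon^3+O(\epsilon^4)$ for $G$ and $1+O(\epsilon^4)$ for every biclique. So this model violates \eqref{eq:biclique} for small $\epsilon>0$.

Fix such an $\epsilon$, small enough that $\theta=(1-\epsilon)/(1+\epsilon)$ satisfies $\theta^{-2}\le3/2$. The Ising edge weights equal $(1+\epsilon)\theta^{\xi}\theta^{\xi'}F(\xi,\xi')$, where $F(1,1)=\theta^{-2}$ and the other entries of $F$ are $1$. Lemma~\ref{lem:embed} applies to $F$. We keep five spins $x=(s,\xi)$ of $\widehat F$ and attach to them the following integers:
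\[
\begin{array}{c|ccccc}
x&(1,1)&(1,0)&(2,1)&(3,0)&(3,1)\\\hline
a_x&0&3&7&16&16\\
b_x&0&1&2&4&4
\end{array}
\]
For a large integer $M$, define an antiferromagnetic model on these spins by
\[
\lambda(x)=M^{-a_x},\qquad H(x,y)=u(x)u(y)\widehat F(x,y),\qquad u(x)=\theta^{\xi}M^{b_x}.
\]
By rescaling, this is the same as using $\widehat F$ and giving $x$ the weight $\theta^{d\xi}M^{db_x-a_x}$ at each vertex of degree $d$. The exponent $db_x-a_x$ is largest exactly on
\[
\{(1,0),(1,1)\}\text{ for }d=3,\qquad\{(1,0),(2,1)\}\text{ for }d=4,\qquad\{(3,0),(3,1)\}\text{ for }d=5.
\]
Between any two of these three sets, $\widehat F$ agrees with $F$.

Both sides of \eqref{eq:main} are homogeneous of degree one in each $\lambda_v$ and each $f_{uv}$. We may thus divide each $\lambda_v$ by its largest power of $M$ and let $M\to\infty$. The ratio of the two sides of \eqref{eq:biclique} converges to the corresponding ratio for the Ising model, which exceeds $1$. \qed

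\subsection{Regular graphs}

We prove the lower bound in Theorem~\ref{thm:rho}. Since $\rho_d\ge1$, we may assume that $d$ is large. Here a proper $3$-coloring imposes the lists, at a bounded cost per vertex. Many copies of a critical Ising model then more than repay this cost.

Let $S_n$ be a sum of $n$ independent uniform signs, and let $W_n=\EE\exp(S_n^2/(2n))$. We recall the classical estimate for the critical Curie--Weiss model (see~\cite{EN}). Gaussian integration gives
\[
W_n=\sqrt{\frac{n}{2\pi}}\int_\RR e^{-n(t^2/2-\log\cosh t)}\,dt.
\]
The function $t^2/2-\log\cosh t$ lies between two positive multiples of $\min\{t^2,t^4\}$. Hence $W_n=\Theta(n^{1/4})$.

For a $d$-regular graph $G$ on $n$ vertices, put $I(G)=\EE\exp\bigl(\frac1d\sum_{uv\in E(G)}\xi_u\xi_v\bigr)$, where the $\xi_v$ are independent uniform signs. Given their sum $S$, each product $\xi_u\xi_v$ has mean $(S^2-n)/(n(n-1))$. Jensen's inequality therefore gives the first of the bounds
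\begin{equation}\label{eq:CW}
I(G)\ge\EE\exp\Bigl(\frac{S^2-n}{2(n-1)}\Bigr)\ge e^{-1}W_n,\qquad I(K_{d,d})\le W_{2d}.
\end{equation}
The second follows from $S'S''/d\le(S'+S'')^2/(4d)$, where $S'$ and $S''$ are the sums over the two sides.

Let $h=\lceil d/4\rceil$. The graph $K_{2,2,2}$ is a disjoint union of four perfect matchings, so its blow-up $K_{2h,2h,2h}$ is a disjoint union of $4h$ perfect matchings. Let $G$ be the union of $d$ of them. Then $G$ is $d$-regular and $3$-colorable, and it has $n=3d/2+O(1)$ vertices.

Let $N=\lfloor d/5\rfloor$ and $\Xi=\{-1,1\}^N$, and define
\[
F(\xi,\xi')=\exp\bigl((N+\langle\xi,\xi'\rangle)/d\bigr).
\]
The entries of $F$ lie in $[1,e^{2/5}]\subset[1,3/2]$. The matrix $F-J$ is positive semidefinite, by the power series of $e^t-1$ and the Schur product theorem. So $H=\widehat F$ is antiferromagnetic. Give every spin of $F$ and of $H$ the weight $2^{-N}$. The coordinates of $\Xi$ are independent, so every $d$-regular graph $G'$ satisfies
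\[
\hom(G',F)=\bigl(e^{|V(G')|/2}I(G')\bigr)^N.
\]

Fixing the first component of each spin according to a proper $3$-coloring shows that $\hom(G,H)\ge\hom(G,F)$. The entrywise bound in Lemma~\ref{lem:embed} shows that $\hom(K_{d,d},H)\le3^{2d}\hom(K_{d,d},F)$. With \eqref{eq:CW}, we obtain
\[
\rho_d\ge\frac13\cdot\frac{(e^{-1}W_n)^{N/n}}{W_{2d}^{N/(2d)}}\ge c\,d^{\frac14\left(\frac2{15}-\frac1{10}\right)}=c\,d^{1/120},
\]
because $N/n=\frac2{15}+O(1/d)$ and $N/(2d)=\frac1{10}+O(1/d)$. \qed

\section{A polynomial bound for all antiferromagnetic models}\label{sec:upper}

We now prove that $\rho_d\le d^C$. Throughout, $d\ge2$, $d'=d/(d-1)$, and all implied constants are absolute.

\subsection{Normalization}

The following use of an induced matrix norm is borrowed from~\cite{GSV}.

\begin{lemma}\label{lem:normal}
In bounding $\rho_d$, we may assume that the weight function is a probability measure $\pi$, that $H(x,y)=1-\langle p_x,p_y\rangle$ for Euclidean vectors with $|p_x|\le1$, and that $\sum_{x,y}\pi(x)\pi(y)H(x,y)=1$.
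\end{lemma}

\begin{proof}
Delete the zero rows. Choose $f\ge0$ with $\|f\|_{d',\lambda}=1$ to maximize $Q=\alpha^\T H\alpha$, where $\alpha=\lambda f$. Then $Q>0$, and $u=H\alpha/\sqrt Q$ is positive by Lemma~\ref{lem:lorentz}. So $f>0$: raising a zero coordinate to $t$ would gain order $t$ at a cost of order $t^{d'}$. Lagrange multipliers now show that $u$ is proportional to $f^{1/(d-1)}$. Hence $\lambda u^d$ is proportional to the probability measure $\pi=\alpha u/\sqrt Q$.

Replace $H$ by $H(x,y)/(u(x)u(y))$ and $\lambda$ by $\pi$. By rescaling, this does not change the ratio that defines $\rho_d$. The new matrix has mean $1$ under $\pi\times\pi$. By Lemma~\ref{lem:lorentz} it equals $J$ minus a Gram matrix, and $|p_x|\le1$ because its diagonal is nonnegative.
\end{proof}

Assume this normalization, so that $0\le H\le2$. Put $\sigma=\hom(K_{d,d},H)^{1/d^2}$, and take all norms with respect to $\pi$. For $\alpha,\gamma\colon\Omega\to\RR_{\ge0}$, write $H[\alpha,\gamma]=\sum_{y,z}\pi(y)\pi(z)\alpha(y)\gamma(z)H(y,z)$. Lemma~\ref{lem:apex}, with $m=1$ and $a=n+1=d$, and H\"older's inequality give
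\begin{equation}\label{eq:bilinear}
H[\alpha,\gamma]\le\sigma\|\alpha\|_{d'}\|\gamma\|_{d'}.
\end{equation}
Taking $\alpha=\gamma=1$ shows that $\sigma\ge1$. In particular $\rho_d\le2^{d/2}$, so we assume $d\ge20$ from now on. Set $k=\lfloor d/4\rfloor$.

\subsection{Two entropy inequalities}

For a random vector $X$ of spins, let $D(X)$ be the relative entropy of its law with respect to the product measure with marginals $\pi$. Let $D(X\mid W)$ be the expected relative entropy of its conditional law given $W$. These quantities are nonnegative, obey the chain rule, and can only increase under further conditioning. Call $(\bm Y,\bm Z)\in\Omega^k\times\Omega^k$ \emph{exchangeable} if its law is unchanged by permuting the coordinates of $\bm Y$ and, separately, those of $\bm Z$.

\begin{lemma}\label{lem:reduce}
Let $G=(V,E)$ be $d$-regular, and let $X\in\Omega^V$ be random. There is an exchangeable $(\bm Y,\bm Z)$ such that $(Y_1,Z_1)$ has the law of $(X_u,X_v)$ for an independent uniformly random oriented edge $uv$, and
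\[
\frac{D(X)}{|V|}\ge\Bigl(1-\frac4d\Bigr)\frac{D(\bm Y,\bm Z)}{2k}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the spin at a uniformly random vertex, and let $Z_1,\dots,Z_d$ be the spins of its neighbors in uniformly random order. The sequences
\[
a_j=D(Z_{j+1}\mid Z_1,\dots,Z_j),\qquad b_j=D(Y\mid Z_1,\dots,Z_j)
\]
are nondecreasing. Give the vertices independent uniform times $t_v\in[0,1]$, and expand $D(X)$ by the chain rule in order of time. If $t_v\le1/2$, choose a random neighbor $w$ of $v$, and in the term for $v$ keep only the conditioning on the earlier vertices of $N(w)$. If $t_v>1/2$, keep only the conditioning on the earlier vertices of $N(v)$. Average over $v$ and forget the names of the vertices. Since $G$ is regular, we get
\[
\frac{D(X)}{|V|}\ge\int_0^{1/2}\EE\,a_{\Bin(d-1,t)}\,dt+\int_{1/2}^1\EE\,b_{\Bin(d,t)}\,dt.
\]

In the first integral, the coefficients of the $a_j$ sum to $1/2$. Each is at most $\int_0^1\Pr(\Bin(d-1,t)=j)\,dt=1/d\le1/(2k)$. So this integral is at least $\frac1{2k}\sum_{j<k}a_j=\frac1{2k}D(\bm Z)$, where $\bm Z=(Z_1,\dots,Z_k)$.

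For $t\ge1/2$, the variance bound gives $\Pr(\Bin(d,t)<k)\le\Pr(\Bin(d,1/2)<d/4)\le4/d$. So the second integral is at least $\frac12(1-4/d)b_k$. Finally, let $Y_1,\dots,Y_k$ be conditionally independent copies of $Y$ given $\bm Z$. Then $D(\bm Y,\bm Z)=D(\bm Z)+kb_k$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:pin}
If $(\bm Y,\bm Z)$ is exchangeable and $H(Y_1,Z_1)>0$ almost surely, then
\[
\cE:=\EE\log H(Y_1,Z_1)\le\log\sigma+\frac{D(\bm Y,\bm Z)}{dk}+O\Bigl(\frac{\log d}{d}\Bigr).
\]
\end{lemma}

\begin{proof}
For $0\le j<k$, let $\cF_j=(Y_1,\dots,Y_j,Z_1,\dots,Z_j)$, and put
\[
D_j=D(Y_k\mid\cF_j)+D(Z_k\mid\cF_j),\qquad e_j=\cE-\log\sigma-D_j/d.
\]
The $e_j$ are nonincreasing and at most $1$. By the chain rule and exchangeability, $\sum_{j<k}D_j\le D(\bm Y,\bm Z)$. So it suffices to show that the average of the $e_j$ is $O(\log k/k)$. We will prove that
\begin{equation}\label{eq:recursion}
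e_j\le\frac45e_i+\frac4{j-i}\qquad\text{for }0\le i<j\le k/2.
\end{equation}
This implies $e_j\le720/(j+1)$ for $j\le k/2$, by induction. Indeed, the bound is trivial for $j<720$. For larger $j$, take $i=j-\lfloor(j+1)/10\rfloor$. Then $i+1\ge0.9(j+1)$ and $j-i\ge(j+1)/20$, so \eqref{eq:recursion} gives $e_j\le(640+80)/(j+1)$. Monotonicity then gives $e_j=O(1/k)$ for $j>k/2$, and the lemma follows.

To prove \eqref{eq:recursion}, let $f$ and $g$ be the densities, with respect to $\pi$, of $Y_k$ and $Z_k$ given $\cF_i$. Let $f'$ and $g'$ be their densities given $\cF_j$. Put $\phi=(1+f)^{1/d}$ and $\psi=(1+g)^{1/d}$. Using $\log(1+f)\le\log f+1/f$, the same for $g$, and conditional Jensen, we get
\begin{equation}\label{eq:jensen}
\cE\le\frac{D_i+2}{d}+\EE\log R,\qquad R:=\EE\Bigl[\frac{H(Y_k,Z_k)}{\phi(Y_k)\psi(Z_k)}\Bigm|\cF_j\Bigr].
\end{equation}
Write $R=H[f'/\phi,\,g'/\psi]+\Gamma$. We bound the two terms in turn.

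\smallskip\noindent\emph{The product term.}
Let $L=\log^+(f'/(1+f))$ and $\ell=\sum_y\pi(y)f'(y)L(y)$. Define $\ell'$ in the same way from $g$ and $g'$. Since $f'L\le f'\log(f'/f)+f$,
\[
\EE[\ell+\ell']\le D_j-D_i+2.
\]
Split $f'/\phi=\alpha_1+\alpha_2$, where $\alpha_1$ is supported on $\{L\le d-1\}$ and $\alpha_2$ on its complement. We have $(f'/\phi)^{d'}\le f'e^{L/(d-1)}$, and $e^t\le1+2t$ on $[0,1]$. Also $\phi\ge1$. Hence
\[
\|\alpha_1\|_{d'}\le1+\frac{2\ell}{d-1},\qquad\|\alpha_2\|_1\le\frac{\ell}{d-1}.
\]
Split $g'/\psi=\gamma_1+\gamma_2$ in the same way. Apply \eqref{eq:bilinear} to $H[\alpha_1,\gamma_1]$. For the other three terms, use $H\le2\sigma$ and $\|\cdot\|_1\le\|\cdot\|_{d'}$. This gives
\begin{equation}\label{eq:product}
H[f'/\phi,\,g'/\psi]\le\sigma\bigl(\|\alpha_1\|_{d'}+2\|\alpha_2\|_1\bigr)\bigl(\|\gamma_1\|_{d'}+2\|\gamma_2\|_1\bigr)\le\sigma\exp\Bigl(\frac{4(\ell+\ell')}{d-1}\Bigr).
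\end{equation}

\smallskip\noindent\emph{The covariance term.}
The vectors $\xi_r=(1,p_{Y_r})/\phi(Y_r)$ and $\zeta_r=(1,-p_{Z_r})/\psi(Z_r)$ have squared length at most $2$, and $R=\EE[\langle\xi_k,\zeta_k\rangle\mid\cF_j]$. Let $\bar\xi$ and $\bar\zeta$ be their averages over $j<r\le k$. By exchangeability,
\[
\Gamma=\EE\bigl[\langle\bar\xi-\EE[\bar\xi\mid\cF_j],\ \bar\zeta-\EE[\bar\zeta\mid\cF_j]\rangle\bigm|\cF_j\bigr].
\]
The functions $\phi$ and $\psi$ depend only on $\cF_i$, so the $\xi_r$ with $r>i$ are exchangeable. For coefficients $(c_r)_{r>i}$ summing to zero, it follows that
\[
\EE\Bigl|\sum_rc_r\xi_r\Bigr|^2=\bigl(\EE|\xi_k|^2-\EE\langle\xi_k,\xi_{k-1}\rangle\bigr)\sum_rc_r^2\le4\sum_rc_r^2.
\]
The average $\tilde\xi$ of $\xi_r$ over $i<r\le j$ is determined by $\cF_j$. Therefore
\[
\EE\bigl|\bar\xi-\EE[\bar\xi\mid\cF_j]\bigr|^2\le\EE|\bar\xi-\tilde\xi|^2\le\frac4{j-i}+\frac4{k-j}\le\frac8{j-i}.
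\]
The same holds for $\bar\zeta$, so $\EE|\Gamma|\le8/(j-i)$ by Cauchy--Schwarz.

\smallskip
The right side of \eqref{eq:product} is at least $1$, so $\log R\le\log\sigma+\frac{4(\ell+\ell')}{d-1}+|\Gamma|$. Substituting into \eqref{eq:jensen} and using $4/(d-1)\le5/d$, we find
\[
e_i\le\frac2d+\frac5d(D_j-D_i+2)+\frac8{j-i}\le5(e_i-e_j)+\frac{20}{j-i}.
\]
This is \eqref{eq:recursion}.
\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:rho}}

Let $G$ be $d$-regular on $n$ vertices. Since $\sigma\ge1$, we may assume that $\hom(G,H)\ge1$. Let $X$ have law proportional to $\prod_{uv}H(x_u,x_v)\prod_v\pi(x_v)$, and take $(\bm Y,\bm Z)$ from Lemma~\ref{lem:reduce}. Then
\[
\frac1n\log\hom(G,H)=\frac d2\,\cE-\frac{D(X)}n.
\]
The left side is nonnegative and $\cE\le\log2$, so $D(X)/n\le d$. Lemma~\ref{lem:reduce} now gives $D(\bm Y,\bm Z)/(2k)\le D(X)/n+O(1)$. By Lemma~\ref{lem:pin},
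\[
\frac1n\log\hom(G,H)\le\frac d2\log\sigma+O(\log d)=\frac1{2d}\log\hom(K_{d,d},H)+O(\log d).\qed
\]

\end{document}
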